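\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\G}{\Gamma}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathscr L}
\newcommand{\W}{\mathcal W}
\newcommand{\nn}{\mathbf n}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\reach}{reach}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\begin{document}
\title[Phase-field Willmore flow for general data]{Sharp interface limit of the phase-field Willmore flow for general initial data}
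\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in dimensions two and three the phase-field Willmore flow converges to the Willmore flow whenever the initial data converge in $L^1$ and their energies converge. The convergence holds as long as the limiting flow is smooth and embedded. In every dimension we prove convergence, with a rate, for data that are flat in the sense of Reifenberg. These include all perturbations of the optimal profile of a fixed small size in $L^\infty$. We also obtain an $L^2$ stability estimate, uniform in the interface thickness $\e$, for perturbations of size $\e^{N/2}$ in dimensions $N=2,3$; in the plane this exponent is optimal. The main step is a regularity estimate for the zero level set of the solution which is uniform in $\e$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the behavior as $\e\to0$ of solutions to
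\begin{equation}\label{model}
\begin{cases}
\e^3\p_t\phi_\e=\e^2\Delta\mu_\e-f''(\phi_\e)\mu_\e&\text{in }\Omega\times(0,T],\\
\e\mu_\e=-\e^2\Delta\phi_\e+f'(\phi_\e)&\text{in }\Omega\times(0,T],\\
\phi_\e=1,\quad\p_\nu\phi_\e=0&\text{on }\p\Omega\times(0,T],
\end{cases}
\end{equation}
where $\Omega\subset\R^N$, $N\ge2$, is a smooth bounded domain and $f(u)=\frac14(1-u^2)^2$. Initial data $\phi_{\e,0}$ are always continuous on $\overline\Omega$ and equal to $1$ on $\p\Omega$. Data and solutions are extended by $1$ outside $\Omega$. The system is the gradient flow of
\[
\mathcal E_\e(\phi)=\frac1{2\e}\int_\Omega\big(\e\Delta\phi-\e^{-1}f'(\phi)\big)^2dx,
\]
a modification by Bellettini and Paolini \cite{BP} of a functional of De Giorgi. Write
\[
\theta(z)=\tanh(z/\sqrt2),\qquad\sigma=\int_\R\theta'^2dz.
\]
On smooth interfaces, and along sequences with bounded Allen--Cahn energy, $\mathcal E_\e$ $\Gamma$-converges to the Willmore energy $\frac\sigma2\int H^2$. This is due to R\"oger and Sch\"atzle \cite{RS} for $N=2,3$, and was recently extended to all dimensions by Freguglia and Inversi \cite{FI}.

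The formal expansions of \cite{LM,XW} predict that the zero level set of $\phi_\e$ moves in the limit by the Willmore flow
\begin{equation}\label{willmore}
V=\W:=\Delta_\G H+H|A|^2-\tfrac12H^3 .
\end{equation}
Here $V$ is the velocity in the direction of the outer normal $\nn$, $A=\nabla\nn$ is the second fundamental form, and $H=\tr A$.

The first proof was given by Fei and Liu \cite{FL}, for $N=2,3$, by the method of \cite{ABC,dMS}. They construct an approximate solution $\phi_a$ of high order and assume that
\begin{equation}\label{FLhyp}
\|\phi_{\e,0}-\phi_a(\cdot,0)\|_{L^2(\Omega)}\le C_{in}\,\e^{7/2}.
\end{equation}
They show that the error remains $O(\e^{7/2})$ for a short time, and up to time $T$ if $C_{in}$ is small. Y.~Chen \cite{YC} treated the mass-preserving flow on a torus in every dimension, for initial errors $O(\e^{\max\{N,5\}})$. Liu and Yang \cite{LY} constructed particular radial solutions. The hypotheses of \cite{FL,YC} prescribe the datum beyond its leading order. In general they exclude even the optimal profile $\theta(\dist/\e)$, which differs from $\phi_a$ by a term of order $\e^{5/2}$ in $L^2$.

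\subsection{Statement of Main Results}
Throughout, $\G_t=\p\Omega^-_t$, $0\le t\le T$, is a smooth solution of \eqref{willmore} consisting of nonempty compact embedded hypersurfaces, with $\Omega_t^-\Subset\Omega$. Its signed distance, negative in $\Omega_t^-$, is $d_\G(x,t)$. We put $\G^\e_t=\{\phi_\e(\cdot,t)=0\}$ and let $d_\e$ be the distance to $\G^\e_t$, taken with the sign of $\phi_\e$. The Hausdorff distance is denoted by $\dist_{\mathcal H}$.

For a gradient flow, the natural assumption is that the data form a recovery sequence for the energy, as in \cite{SS}. Our main result is that this suffices, even with a small excess of energy.

\begin{theorem}\label{thm:energy}
Let $N\in\{2,3\}$. There is $\gamma=\gamma(\Omega)>0$ with the following property. Suppose that $\phi_{\e,0}\in1+H^2_0(\Omega)$ and
\begin{equation}\label{recovery}
\phi_{\e,0}\to\sgn d_\G(\cdot,0)\ \text{ in }L^1(\Omega),\qquad
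\limsup_{\e\to0}\mathcal E_\e(\phi_{\e,0})\le\frac\sigma2\int_{\G_0}H^2+\gamma .
\end{equation}
Then
\begin{equation}\label{hausdorff}
\lim_{\e\to0}\ \sup_{0\le t\le T}\dist_{\mathcal H}(\G^\e_t,\G_t)=0 .
\end{equation}
Moreover, uniformly for $t$ in compact subsets of $(0,T]$, the sets $\G^\e_t$ converge to $\G_t$ in $C^4$ as normal graphs, $\phi_\e\to\sgn d_\G$ in $L^1(\Omega)$, and $\mathcal E_\e(\phi_\e)\to\frac\sigma2\int_{\G_t}H^2$.
\end{theorem}

We deduce this from a quantitative theorem which holds in all dimensions and involves no energy bound. Let
\[
\mathcal P=\{1,-1\}\cup\{y\mapsto\theta(\xi\cdot y-a):\ |\xi|=1,\ a\in\R\}.
\]

\begin{definition}
A datum $\phi_{\e,0}$ is \emph{$(\delta,r_0)$-flat} if the following hold.
\begin{itemize}
\item[(F1)] For each $x\in\R^N$ there is $p\in\mathcal P$ with $|\phi_{\e,0}(x+\e y)-p(y)|\le\delta$ for $|y|\le1$.
\item[(F2)] For each $x\in\G^\e_0$ and $r\in[\e,r_0]$, the set $\G^\e_0\cap B_r(x)$ lies within distance $\delta r$ of a hyperplane through $x$.
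\end{itemize}
\end{definition}

The hyperplane may depend on $x$ and $r$, so $\G_0^\e$ need not be a graph over $\G_0$.

\begin{theorem}\label{thm:flat}
Let $N\ge2$. There is $\delta=\delta(\Omega)>0$, and for each $r_0>0$ there are $\omega_0,C>0$ depending on $\Omega,\G,T,r_0$, such that the following holds. Let $\e\le\omega\le\omega_0$, let $\phi_{\e,0}$ be $(\delta,r_0)$-flat, and suppose that
\begin{equation}\label{sign0}
\pm\phi_{\e,0}>0\quad\text{where}\quad\pm d_\G(\cdot,0)\ge\omega .
\end{equation}
Then the solution of \eqref{model} exists on $[0,T]$, and:
\begin{itemize}
\item[(i)] for $0\le t\le T$ we have $\pm\phi_\e>0$ where $\pm d_\G\ge C\omega$, and hence $\dist_{\mathcal H}(\G^\e_t,\G_t)\le C\omega$;
\item[(ii)] for $\e^4\le t\le T$ the set $\G_t^\e$ is a smooth hypersurface, and
\[
\|\phi_\e-\theta(d_\e/\e)\|_{L^\infty(\Omega)}\le C\e^2t^{-1/2};
\]
\item[(iii)] for $C\omega^4\le t\le T$ it is the normal graph over $\G_t$ of a function $h$ with $|\nabla^kh|\le C\omega\,t^{-k/4}$ for $0\le k\le4$.
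\end{itemize}
\end{theorem}

Translations of $\G$ show that the linear dependence on $\omega$ in (i) cannot be improved. Our third result is a stability estimate near the optimal profile $\Phi_\e=\theta(d_\G(\cdot,0)/\e)$.

\begin{theorem}\label{thm:stab}
Let $N\ge2$. There are $c_0=c_0(\Omega)>0$ and $C,\e_0>0$ depending on $\Omega,\G,T$ such that the following holds for $\e\le\e_0$. Let $\|\bar\phi_{\e,0}-\Phi_\e\|_{L^\infty}\le c_0$, and suppose that either
\[
\text{\rm(a)}\ \ \|\phi_{\e,0}-\bar\phi_{\e,0}\|_{L^\infty}\le c_0,\qquad\text{or}\qquad
\text{\rm(b)}\ \ N\le3\ \text{ and }\ \|\phi_{\e,0}-\bar\phi_{\e,0}\|_{L^2}\le c_0\,\e^{N/2}.
\]
Then both solutions exist on $[0,T]$, $\dist_{\mathcal H}(\G^\e_t,\G_t)\le C\e$ for $\e^4\le t\le T$, and
\begin{equation}\label{lip}
\sup_{0\le t\le T}\|\phi_\e-\bar\phi_\e\|_{L^2(\Omega)}\le C\|\phi_{\e,0}-\bar\phi_{\e,0}\|_{L^2(\Omega)} .
\end{equation}
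\end{theorem}

To compare with \cite{FL}, take $\bar\phi_{\e,0}=\phi_a(\cdot,0)$. By \cite[Theorem 1.1 and Remark 7.1]{FL}, this datum equals $\Phi_\e+O(\e^2)$, and $\|\bar\phi_\e-\phi_a\|_{L^2}\le C\e^{7/2}$ up to time $T$. Under (b) we therefore get
\[
\sup_{0\le t\le T}\|\phi_\e-\phi_a\|_{L^2}\le C\big(\|\phi_{\e,0}-\phi_a(\cdot,0)\|_{L^2}+\e^{7/2}\big).
\]
So the estimate of Fei and Liu holds on the whole interval for every $C_{in}$, and the admissible initial error grows from $\e^{7/2}$ to $c_0\e^{N/2}$. In the plane this is optimal up to the value of $c_0$.

\begin{proposition}\label{prop:sharp}
Let $\Omega=B_3\subset\R^2$, $T=\frac12$ and $\G_t=\{|x|^4=1+2t\}$. There are smooth data with $\|\phi_{\e,0}-\Phi_\e\|_{L^2}\le C\e$ such that, for each $t\in(0,T]$, $\phi_\e(\cdot,t)\to1$ in the disc $\{|x|^4<2t\}\subset\Omega_t^-$.
\end{proposition}

In particular, the energy condition cannot be dropped from Theorem \ref{thm:energy}.

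\begin{rmk}
For $N\ge4$, an additional sphere of radius $\sqrt\e$ has vanishing energy, so \eqref{recovery} does not imply \eqref{hausdorff}. We do not know whether it still implies $L^1$ convergence at positive times. In those dimensions our results are Theorem \ref{thm:flat} and Theorem \ref{thm:stab}(a).
\end{rmk}

\subsection{Outline of the Proof}
Under \eqref{recovery} the level set may lie much farther than $\e$ from $\G_t$, so one cannot linearize at a profile built on $\G_t$. We build the profile on $\G^\e_t$ instead. For the elliptic Allen--Cahn equation, the use of the nodal set in this way is familiar from the work of Wang and Wei \cite{WW}. Our difference between solution and profile vanishes on $\G^\e_t$. This determines its component along $\theta'$ in terms of the other components, which are exponentially damped. As a result, if $\G^\e_t$ is regular at a scale $r\gg\e$, then
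\[
|V-\W|\le Cr^{-3}(\e/r)^{5/3}\quad\text{on }\G^\e_t .
\]
Only the spectral gap of a one-dimensional operator is needed for this.

Next we show that flat data become regular at the scale $t^{1/4}$. This is a blow-up argument in the spirit of White \cite{Wh}. It is modeled on the smoothing of Reifenberg sets by mean curvature flow, due to Hershkovits \cite{He}, and uses scale-invariant norms like those of Koch and Lamm \cite{KL}. With $r=t^{1/4}$, the time integral of the error above over $t\ge\e^4$ is $O(\e)$, which leads to Theorem \ref{thm:flat}. Finally, we show that \eqref{recovery} implies flatness, using the theorems of R\"oger--Sch\"atzle \cite{RS}, Allard \cite{Al} and K.~Wang \cite{KW}.

Section \ref{sec:pre} collects the parabolic and geometric tools. The estimate for $V-\W$ is proved in Section \ref{sec:app}, with the algebra deferred to Appendix \ref{app}. Section \ref{sec:layer} treats the initial layer. Theorems \ref{thm:flat} and \ref{thm:energy} are proved in Sections \ref{sec:flat} and \ref{sec:energy}. Section \ref{sec:stab} contains the proofs of Theorem \ref{thm:stab} and Proposition \ref{prop:sharp}.

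\section{Preliminaries}\label{sec:pre}

\subsection{Conventions and the rescaled equation}
Constants $c,C$ never depend on $\e\in(0,1]$. They may depend on $\Omega$, and on $\G,T$ in statements involving $\G$. We mostly work with $u(x,\tau)=\phi_\e(\e x,\e^4\tau)$ on $D=\e^{-1}\Omega$. It solves
\begin{equation}\label{eq:u}
\p_\tau u+F(u)=0,\qquad F(u)=L_uw(u),
\end{equation}
where $w(u)=-\Delta u+f'(u)$ and $L_u=-\Delta+f''(u)$. The linearization of $F$ is $F'(u)=L_u^2+f'''(u)w(u)$.

The semigroup of $\Delta^2$ with clamped boundary conditions satisfies
\[
\|\nabla^je^{-\tau\Delta^2}g\|_\infty\le C\tau^{-j/4}\|g\|_\infty\qquad(j\le3,\ \tau\le1).
\]
See \cite[Section 3.2]{Lu} for $\Omega$; by scaling, the same constant serves for $D$. We have
\[
F(u)=\Delta^2u-2f''(u)\Delta u-f'''(u)|\nabla u|^2+f'(u)f''(u).
\]
A contraction argument in the norm $\sup_\tau\sum_{j\le2}\tau^{j/4}\|\nabla^ju\|_\infty$, followed by the local parabolic estimates of \cite{So}, gives the following standard facts.
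\begin{itemize}
\item[(P1)] There is a unique maximal solution. It is continuous up to $\tau=0$, smooth for $\tau>0$, and depends smoothly on the datum. It continues as long as it is bounded.
\item[(P2)] If $|u|\le2$ on $[0,\tau_1]$, then $|\nabla u|^2+|\nabla^2u|\le C(1+\tau^{-1/2})$ there. For $\frac12\le\tau\le\tau_1$, all space-time derivatives of order $k$ are bounded by a constant $C_k$.
\item[(P3)] Let $\bar u(x)$ be smooth, equal to $1$ near $\p D$, with $\|\bar u\|_{C^2}\le C$. As long as $|u|\le2$ and $\tau\le\tau_0$,
\[
\|u(\tau)-\bar u\|_\infty\le C(\tau_0)\big(\|u(0)-\bar u\|_\infty+\|F(\bar u)\|_\infty\big).
\]
\end{itemize}
We often use interpolation on unit balls in the following form. If all derivatives of $g$ are bounded by fixed constants and $|g|\le m\le1$, then
\begin{equation}\label{interp}
\|g\|_{C^k}\le C_{k,\vartheta}\,m^{\vartheta}\qquad\text{for all }k\text{ and all }\vartheta\in(0,1).
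\end{equation}

\begin{lemma}\label{lem:short}
Fix $\tau_0\ge1$. Let $u_n$ be solutions on domains $D_n=\e_n^{-1}\Omega$ whose data satisfy {\rm(F1)} with $\delta_n\to0$. For large $n$ they exist on $[0,\tau_0]$, and
\[
\sup_{\tau\le\tau_0}\|u_n(\tau)-u_n(0)\|_\infty\to0 .
\]
For any points $x_n$, a subsequence of $u_n(x_n+\cdot,\cdot)$ converges locally uniformly to a time-independent $p\in\mathcal P$. If $p$ is not constant, then $\dist(x_n,\p D_n)\to\infty$ and the convergence is smooth for $1\le\tau\le\tau_0$.
\end{lemma}

\begin{proof}
The set $\mathcal P$ is compact in $C^\infty_{loc}$, and two of its elements that agree on an open set coincide. Hence (F1) implies that $u_n(x_n+\cdot,0)$ subconverges locally uniformly to some $p\in\mathcal P$. If $x_n$ stays at bounded distance from $\R^N\setminus D_n$, then $p$ takes the value $1$, so $p\equiv1$.

Take a partition of unity $\chi_i$ subordinate to a lattice of unit balls. Let $p_{n,i}\in\mathcal P$ approximate $u_n(0)$ on the $i$-th ball as in (F1), but put $p_{n,i}=1$ if the ball is not contained in $D_n$. Set $\bar u_n=\sum_i\chi_ip_{n,i}$. By the first paragraph, $\|\bar u_n-u_n(0)\|_\infty\to0$, and all translates of $\bar u_n$ subconverge smoothly to elements of $\mathcal P$. Since $F$ vanishes on $\mathcal P$, we get $\|F(\bar u_n)\|_\infty\to0$. The lemma now follows from (P1)--(P3).
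\end{proof}

\subsection{A linear decay estimate}
The operator $\LL=-\p_z^2+f''(\theta)$ on $L^2(\R)$ has kernel spanned by $\theta'$, and $\LL\ge\frac32$ on the orthogonal complement. We also have
\begin{equation}\label{ident}
\LL(z\theta')=-2\theta'',\qquad\LL\theta''=-f'''(\theta)\theta'^2 .
\end{equation}
Write $x=(y,z)\in\R^{N-1}\times\R$ and $L_0=\LL-\Delta_y$. The projection $\Pi g=\sigma^{-1}\theta'\int g\theta'\,dz$ is bounded on $L^\infty$ and commutes with $L_0$.

\begin{lemma}\label{lem:decay}
Let $T_0\ge1$, and let $\psi$ be a smooth solution, with bounded derivatives, of $\p_\tau\psi+P^2\psi=g$ for $0\le\tau\le T_0$. Assume either that $P=L_0$ on $\R^N$ and $\Pi\psi=0$, or that $P=2-\Delta$ on $D$ and $\psi=\p_\nu\psi=0$ on $\p D$. Then, with constants independent of $T_0$,
\[
\|\psi(T_0)\|_\infty\le C\big(e^{-cT_0}\|\psi(0)\|_\infty+\|g\|_\infty\big).
\]
\end{lemma}

\begin{proof}
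Fix $x_0$. Let $q=\exp(-b\sqrt{1+|x-x_0|^2})$ with $b>0$ small, and put $\varphi=q\psi$. In the first case,
\[
\int\varphi\theta'dz=\int\varphi\,\Big(1-\frac{q(y,0)}{q(y,z)}\Big)\theta'dz ,
\]
and the bracket is bounded by $b|z|e^{b|z|}$. Thus $\|\Pi\varphi\|_{L^2}\le Cb\|\varphi\|_{L^2}$, and the spectral gap gives $\|P\varphi\|_{L^2}\ge c\|\varphi\|_{H^2}$. In the second case this inequality holds because $\varphi\in H^2_0(D)$. In both cases
\[
\int P\psi\,P(q^2\psi)\ge\|P\varphi\|_{L^2}^2-Cb\|\varphi\|_{H^2}^2 .
\]
Fix $b$ small and test the equation with $q^2\psi$. This gives $\frac d{d\tau}\|\varphi\|_{L^2}^2+c\|\varphi\|_{L^2}^2\le C\|g\|_\infty^2$. Finally, the local $L^p$ estimates \cite{So} bound $|\psi(x_0,T_0)|$ by $C\|g\|_\infty$ plus a multiple of the $L^2$ norm of $\psi$ on $B_1(x_0)\times[T_0-1,T_0]$.
\end{proof}

\subsection{Geometry of the level set}
Let $M_\tau=\{u(\cdot,\tau)=0\}$, and let $d$ be the distance to $M_\tau$ with the sign of $u$. When $0$ is a regular value, $\nn,A,H,V,\W$ refer to $M_\tau$, and we put
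\[
E=V-\W,\qquad[M_\tau]_\rho=\sup_{M_\tau}\Big(\sum_{k=0}^3\rho^{1+k}|\nabla^kA|+\sum_{k=0}^1\rho^{3+k}|\nabla^kV|\Big).
\]
By \cite[Theorem 4.18]{Fe}, the width of the largest tubular neighborhood of $M$ is
\begin{equation}\label{reach}
\reach M=\inf_{x\ne x'\in M}\frac{|x'-x|^2}{2|(x'-x)\cdot\nn(x)|}.
\end{equation}
It is continuous along smooth families of compact embedded hypersurfaces. The small constant $m_0$ in the next definition is fixed in Proposition \ref{prop:key}.

\begin{definition}
The solution $u$ is \emph{$\rho$-regular} at a time $\tau\ge1$ if $|u|\le2$ on $[0,\tau]$, $M_\tau\neq\emptyset$, and
\begin{itemize}
\item[(R1)] $|\nabla u|\ge\frac12$ on $M_\tau$ and $\|u-\theta(d)\|_\infty\le m_0$;
\item[(R2)] $\reach M_\tau\ge\rho$, \ $\dist(M_\tau,\p D)\ge\rho$, \ and $[M_\tau]_\rho\le1$.
\end{itemize}
\end{definition}

For small $m_0$, (R1) and (P2) give $|u|\ge c\min\{1,|d|\}$. So no new zeros appear at the end of a time interval on which (R1) holds. The conditions are therefore closed in $\tau$, and they persist for a short time when they are strict.

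By (R1) and (P2), all derivatives of $A$ and $V$ are bounded. Applying \eqref{interp} to $\nabla^3A$ and $\nabla V$, we find that a $\rho$-regular solution with $\rho\ge1$ satisfies
\begin{equation}\label{high}
|\nabla^{k+3}A|+|\nabla^{k+1}V|\le C_k\,\rho^{-15/4}\qquad(k\ge0).
\end{equation}
In $\{|d|\le\rho/2\}$ we use the coordinates $x=s+z\nn(s)$, with $s=s(x)\in M_\tau$ and $z=d$. Then $dx=J\,ds\,dz$ with $J=\det(I+zA)$, and
\begin{align}
\Delta&=\p_z^2+\tr\big(A(I+zA)^{-1}\big)\p_z+\Delta_z,\label{lap}\\
\p_\tau&=\p_\tau^\circ-V\p_z+z(I+zA)^{-1}\nabla V\cdot\nabla_s .\label{dt}
\end{align}
Here $\Delta_z$ is the Laplacian of the metric $(I+zA)^2$ on $M_\tau$, and $\p^\circ_\tau$ is the derivative along normal trajectories at fixed $z$. We write $\Delta_M$ for $\Delta_0$.

\subsection{Normal graphs}
Let $\Sigma_t$ be either a fixed hyperplane or the flow $\G_t$, parametrized along normal trajectories. In the second case we only use scales $r\le T^{1/4}$. For a function $h$ on $\Sigma_t$ and $j=4,5$, put
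\[
|h|_{r,j}=\sum_{k=0}^jr^{k-1}|\nabla^kh|+\sum_{k=0}^{j-4}r^{k+3}|\nabla^k\p_th| .
\]
If $|h|_{r,4}$ is small and $E=V-\W$ is computed on the normal graph of $h$, then
\begin{equation}\label{graph}
\p_th+\mathcal F(h)=G,\qquad G=E/(\nn\cdot\nn_\Sigma).
\end{equation}
Here $\mathcal F(0)=0$, and $\mathcal F(h)$ is a sum of terms $c(s,t,h,\nabla h)*\nabla^{k_1}h*\dots*\nabla^{k_m}h$ with $c$ smooth, $m\ge0$, $k_i\ge2$ and $\sum(k_i-1)\le3$. Its linearization $\mathcal A(t)$ at $0$ has principal part $\Delta_\Sigma^2$, and equals $\Delta^2$ for a hyperplane.

In local coordinates put
\[
\tilde h(y,t')=r^{-1}h(ry,t+r^4t'),\qquad\tilde G(y,t')=r^3G(ry,t+r^4t').
\]
By the structure just described, $r^3\mathcal F(h)$ is a smooth function $\tilde{\mathcal F}$ of $(y,t',\tilde h,\dots,\nabla^4\tilde h)$, with bounds independent of $r$. In particular,
\begin{equation}\label{quad}
|\mathcal F(h)-\mathcal A(t)h|\le Cr^{-3}|h|_{r,4}^2 .
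\end{equation}
Below, H\"older norms refer to the parabolic distance $|y|+|t'|^{1/4}$. On $\G_t$, the ball $B_r$ stands for a coordinate ball of radius comparable to $r$.

\begin{lemma}\label{lem:schauder}
There are $\eta_*,C>0$, depending only on $N$ in the case of a hyperplane, with the following property. If $|h|_{r,5}\le\eta_*$ on $B_r\times[t-r^4/4,t]$, then for $j=0,1$
\[
\sum_{k\le j}\|\nabla^k\tilde h\|_{C^{4+1/4}(B_{1/2}\times[-1/8,0])}\le C\Big(\sup|\tilde h|+\sum_{k\le j}\|\nabla^k\tilde G\|_{C^{1/4}}\Big),
\]
where the norms on the right are taken over $B_1\times[-1/4,0]$.
\end{lemma}

\begin{proof}
By interpolation, the hypothesis makes $\tilde h,\dots,\nabla^4\tilde h$ Lipschitz for the parabolic distance. Write $\tilde{\mathcal F}(\tilde h)=\big(\int_0^1D\tilde{\mathcal F}(\lambda\tilde h)d\lambda\big)\tilde h$. For small $\eta_*$ this turns \eqref{graph} into a uniformly parabolic linear equation with H\"older coefficients, and the interior Schauder estimate \cite{So} gives the case $j=0$.

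The derivative $\p_i\tilde h$ solves a linear equation of the same kind, with right-hand side $\p_i\tilde G-(\p_{y_i}\tilde{\mathcal F})(\tilde h)$. The last term vanishes at $\tilde h=0$. So it is controlled by the case $j=0$ on an intermediate cylinder, and the case $j=1$ follows.
\end{proof}

\section{Approximate solutions and the velocity of the level set}\label{sec:app}

Let $u$ be $\rho$-regular on a time interval, with $\rho$ large. Fix an even cut-off $\zeta\in C_c^\infty(-2,2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-1,1]$, and put $\zeta_\rho(z)=\zeta(4z/\rho)$. With the correctors $U_j(s,z)$ of Lemma \ref{lem:inner}, built on $M_\tau$, define
\[
U=\zeta_\rho(d)\,(\theta+U_2+U_3+U_4)+(1-\zeta_\rho(d))\sgn d .
\]
Then $U=0$ on $M_\tau$, $U=1$ near $\p D$, and $U=\theta(d)+O(\rho^{-2})$. All spatial derivatives of $U$ are bounded.

\begin{lemma}\label{lem:res}
We have $\p_\tau U+F(U)=-E(s)\zeta_\rho(d)\theta'(d)+O(\rho^{-19/4})$ uniformly in $D$.
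\end{lemma}

\begin{proof}
The errors caused by the cut-off are smaller than any power of $\rho^{-1}$. By Lemma \ref{lem:inner}, the remainder in $F(U)=\W\theta'+\mathcal R$ is bounded by products of degree at least $2$ and weight at least $5$. If all factors $\nabla^kA$ in such a product have $k\le3$, it is $O(\rho^{-5})$. Otherwise it is $O(\rho^{-15/4}\rho^{-1})$ by \eqref{high}.

Next, $\p_\tau\theta(d)=-V\theta'$. Along normal trajectories the metric changes at the rate $2VA$, and the shape operator at the rate $-\nabla^2V-VA^2$. Hence $\p_\tau^\circ\nabla^kA=O(\rho^{-15/4})$ for every $k$. Each $U_j$ has degree at least $2$, so \eqref{dt} gives $\p_\tau U_j=O(\rho^{-19/4})$.
\end{proof}

\begin{proposition}\label{prop:key}
There are $m_0,\rho_0,C>0$ such that the following holds. If $\rho\ge\rho_0$ and $u$ is $\rho$-regular on $[\tau_1-\rho,\tau_1]$, then at time $\tau_1$
\begin{equation}\label{key}
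\|u-U\|_{C^4(D)}+\|V-\W\|_{L^\infty(M_{\tau_1})}\le C\rho^{-14/3}.
\end{equation}
In particular $\|u-\theta(d)\|_\infty\le C\rho^{-2}$, and both inequalities in {\rm(R1)} are strict at time $\tau_1$.
\end{proposition}

\begin{proof}
The difference $v=u-U$ vanishes on $M_\tau$, satisfies the clamped boundary conditions, and solves
\begin{equation}\label{eq:v}
\p_\tau v+F'(U)v=E\zeta_\rho\theta'+O\big(\|v\|_{C^2}^2+\rho^{-19/4}\big).
\end{equation}
Let $T_0\in[1,\rho]$ be a constant to be chosen. Fix $\tau_*\in[\tau_1-\rho+T_0,\tau_1]$ and put
\[
I=[\tau_*-T_0,\tau_*],\qquad m=\rho^{-19/4}+\sup_{\tau\in I}\|v(\tau)\|_\infty\le m_0+C\rho^{-2}.
\]
The constants below do not depend on $T_0$ or $m_0$.

On $M_\tau$ we have $\p_\tau v=-V\p_zv$. Evaluating \eqref{eq:v} there gives
\begin{equation}\label{Ev}
\|E\|_\infty\le C\big(\|v\|_{C^4}+\rho^{-19/4}\big).
\end{equation}
Applying \eqref{interp} first to $v$ and then to $E$, we get $\|v\|_{C^4}+\|E\|_{C^1}\le Cm^{39/40}$ on $I$. Since $m\ge\rho^{-5}$, it follows that
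\begin{equation}\label{X}
\begin{gathered}
\rho^{-1/4}\big(\|v\|_{C^4}+\|E\|_{C^1}\big)+\|v\|^2_{C^2}+\rho^{-19/4}\le CX,\\
X:=(\rho^{-1/8}+m^{1/2})\,m+\rho^{-19/4}.
\end{gathered}
\end{equation}
We claim that
\begin{equation}\label{contract}
\|v(\tau_*)\|_\infty\le C\big(e^{-cT_0}m+X\big).
\end{equation}
Put $\ell=\rho^{1/4}$.

\emph{Estimate near the level set.} Take any point of $M_{\tau_*}$ as the origin, with normal $e_N$, and write $x=(y,x_N)$. On $B_{4\ell}\times I$ we have $|\nabla^2d|\le C/\rho$ and $|\p_\tau d|+|\p_\tau\nabla d|\le C\rho^{-3}$. Therefore on this set
\[
|d-x_N|+|s(x)-(y,0)|+\sum_{k\le2}|\nabla^k(U-\theta(x_N))|\le C\rho^{-1/2}.
\]
It follows that
\begin{align*}
F'(U)v&=L_0^2v+O(\rho^{-1/2}\|v\|_{C^2}),\\
E(s(x))\theta'(d)&=E(s(y,0))\theta'(x_N)+O(\rho^{-1/2}\|E\|_{C^1}).
\end{align*}
Let $\hat v=\zeta(|y|/\ell)\zeta(x_N/\ell)v$. The commutator of the cut-off with $L_0^2$ contributes $O(\ell^{-1}\|v\|_{C^3})$. By \eqref{eq:v} and \eqref{X},
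\[
\p_\tau\hat v+L_0^2\hat v=\zeta(|y|/\ell)E(s(y,0))\,\theta'(x_N)+O(X)\qquad\text{in }\R^N\times I .
\]
The first term on the right is annihilated by $1-\Pi$. So Lemma \ref{lem:decay} bounds $\psi=(1-\Pi)\hat v(\tau_*)$ by the right side of \eqref{contract}. Since $\hat v(0,\tau_*)=0$,
\[
\hat v(0,x_N,\tau_*)=\psi(0,x_N)-\psi(0,0)\,\theta'(x_N)/\theta'(0).
\]
The origin was an arbitrary point of $M_{\tau_*}$, so \eqref{contract} holds on $\{|d|\le\ell\}$.

\emph{Estimate away from the level set.} Let $\hat v=(1-\zeta(2d/\ell))v$. On its support, $\theta'(d)$ and $U-\sgn d$, together with the derivatives of the latter, are smaller than any power of $\rho^{-1}$. As $f''(\pm1)=2$, we get $\p_\tau\hat v+(2-\Delta)^2\hat v=O(X)$ in $D\times I$. Lemma \ref{lem:decay} now gives \eqref{contract} on $\{|d|\ge\ell\}$.

\emph{Iteration.} Choose $T_0$ large, then $m_0$ small and $\rho_0$ large. Then \eqref{contract} becomes
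\[
\|v(\tau_*)\|_\infty\le\tfrac12\sup_{[\tau_*-T_0,\tau_*]}\|v\|_\infty+C\rho^{-19/4}.
\]
Iterating $\lfloor\rho/T_0\rfloor$ times gives $\|v(\tau_1)\|_\infty\le C\rho^{-19/4}$. Since $\frac{14}3<\frac{19}4$, \eqref{interp} and \eqref{Ev} yield \eqref{key}. Finally, $|\nabla u|=\theta'(0)+O(\rho^{-2})$ on $M_{\tau_1}$, and $\theta'(0)=1/\sqrt2>\frac12$.
\end{proof}

\begin{corol}\label{cor:G}
Fix $c>0$ and let $\tau=t/\e^4$ be sufficiently large. Suppose that $u$ is $c\tau^{1/4}$-regular on $[\tau/2,\tau]$, and that a piece of $\G^\e$ is a normal graph as in Lemma \ref{lem:schauder}, with $r=t^{1/4}$. Then
\[
\|\nabla^j\tilde G\|_{C^{1/4}}\le C(\e t^{-1/4})^{5/4-j},\qquad j=0,1 .
\]
\end{corol}

\begin{proof}
The function $\tilde G$ is unchanged by parabolic rescaling, so we may compute in the variables of $u$, where $r=\tau^{1/4}$. Proposition \ref{prop:key} gives $|G|\le Cr^{-14/3}$ on the cylinder. By (P2) and (R1), all space-time derivatives of $G$ are bounded. By \eqref{interp}, those of order at most two are $O(r^{-9/2})$. Hence $\|\nabla^jG\|_{C^{1/4}}\le Cr^{-9/2}$. Passing to $\tilde G$ multiplies this norm by at most $r^{3+j+1/4}$.
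\end{proof}

\section{The initial layer}\label{sec:layer}

For a small constant $\eta=\eta(N)\le\frac1{100}$, fixed in the next lemma, consider the property
\[
(\mathrm H_\tau)\qquad u\text{ is $\tau^{1/4}$-regular at time $\tau$, and }[M_\tau]_{\tau^{1/4}}\le\eta .
\]

\begin{lemma}\label{lem:rigid}
Let $u_n$ satisfy $(\mathrm H_\tau)$ for $1\le\tau\le\tau_n$, where $\tau_n\to\infty$. Let $x_n\in M^n_{\tau_n}$, and put $\tilde M^n_t=\tau_n^{-1/4}(M^n_{\tau_nt}-x_n)$. Suppose that all limit points of the sets $\tilde M^n_{1/\tau_n}$ lie in a hyperplane $\Sigma$. Then, in each compact subset of $\R^N\times(0,1]$ and for large $n$, $\tilde M^n_t$ is the graph of a single function $h_n$ over $\Sigma$, and $|h_n|_{1,5}\to0$ uniformly.
\end{lemma}

\begin{proof}
The normal speed of $\tilde M^n_t$ is at most $\eta t^{-3/4}$, so its points move by at most $4\eta t^{1/4}$ up to time $t$. Fix $R\ge2$ and $t_0>0$. For large $n$ and $t\in[t_0,1]$, the set $\tilde M^n_t\cap B_{R+2}$ then meets $B_1$ and lies within $5\eta t^{1/4}$ of $\Sigma$.

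Consider the height above $\Sigma$ along a geodesic of length $t^{1/4}$ starting in $B_{R+1}$. Its oscillation is at most $10\eta t^{1/4}$, and its second derivative is at most $\eta t^{-1/4}$ in absolute value. So its initial derivative is at most $11\eta$. Thus the tangent planes are almost parallel to $\Sigma$. By \eqref{reach} and $\reach\tilde M_t^n\ge t^{1/4}$, no two points of $\tilde M^n_t\cap B_{R+1}$ lie on the same normal line of $\Sigma$. The projection to $\Sigma$ is therefore an injective local diffeomorphism, and it is proper over the disc of radius $R$. We obtain a single graph $h_n$ over that disc, with $|h_n|_{t^{1/4},5}\le C\eta$, where $C=C(N)$.

For small $\eta$, Lemma \ref{lem:schauder} and Corollary \ref{cor:G} bound $h_n$ and $\nabla h_n$ locally in $C^{4+1/4}$. A subsequence converges locally uniformly, with all the derivatives occurring in $|\cdot|_{1,5}$, to a solution $h$ of $\p_th+\mathcal F(h)=0$ on $\Sigma\times(0,1]$. It satisfies
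\[
S:=\sup|h|_{t^{1/4},5}\le C\eta .
\]
In particular $h(t)\to0$ uniformly as $t\to0$. By \eqref{quad}, $|\p_th+\Delta^2h|\le CS^2t^{-3/4}$. Since $e^{-t\Delta^2}$ is uniformly bounded on $L^\infty(\Sigma)$, Duhamel's formula gives $|h|\le CS^2t^{1/4}$. Lemma \ref{lem:schauder} with $G=0$ now gives $S\le CS^2$. Hence $S=0$ if $\eta$ is small enough, depending only on $N$.
\end{proof}

\begin{proposition}\label{prop:layer}
There is $\delta=\delta(\Omega)>0$ with the following property. Suppose that the datum is $(\delta,r_0)$-flat, $R:=r_0/\e\ge1/\delta$, $M_0\ne\emptyset$, and $\dist(M_0,\p D)\ge R$. Then $(\mathrm H_\tau)$ holds for $1\le\tau\le(\delta R)^4$. Moreover, $M_\tau$ lies within distance $1+\tau^{1/4}$ of $M_0$ for $0\le\tau\le(\delta R)^4$.
\end{proposition}

\begin{proof}
Suppose that $u_n$ are counterexamples with $\delta_n\to0$. Fix $\tau_0$ and apply Lemma \ref{lem:short}. Near any of its points, $M^n_\tau$ converges smoothly to a static hyperplane for $1\le\tau\le\tau_0$. Also $u_n-\theta(d)\to0$ uniformly: when the local limit $p$ is $\pm1$, the signed distance tends to $\pm\infty$. So for large $n$, $(\mathrm H_\tau)$ holds on $[1,\tau_0]$, and $M^n_\tau$ lies within distance $1$ of $M^n_0$ for $\tau\le1$. As long as $(\mathrm H_\tau)$ persists, $M_\tau^n$ then lies within $1+4\eta\tau^{1/4}$ of $M^n_0$.

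Hence there is a largest time $\tau_n<(\delta_nR_n)^4$ up to which $(\mathrm H_\tau)$ holds, and $\tau_n\to\infty$. One of the inequalities in $(\mathrm H_{\tau_n})$ must be an equality. By Proposition \ref{prop:key}, it is not one of those in (R1). It is not the bound on the distance to $\p D$ either, since $\tau_n^{1/4}\le\delta_nR_n$. So there is $x_n\in M^n_{\tau_n}$ for which one of the following holds:
\begin{itemize}
\item the supremum defining $[M^n_{\tau_n}]_{\tau_n^{1/4}}$ is attained at $x_n$ and equals $\eta$;
\item for some $x'_n$, the quotient in \eqref{reach} at $(x_n,x_n')$ is at most $2\tau_n^{1/4}$. In this case $|x_n'-x_n|\le4\tau_n^{1/4}$.
\end{itemize}
Apply (F2) at a point of $M^n_0$ nearest to $x_n$, with the radius $\delta_n^{-1/2}\tau_n^{1/4}\le R_n$. In this ball, $M_0^n$ lies within $\delta_n^{1/2}\tau_n^{1/4}$ of a hyperplane. A subsequence therefore satisfies the hypothesis of Lemma \ref{lem:rigid}, whose conclusion excludes both alternatives.
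\end{proof}

\section{Proof of Theorem \ref{thm:flat}}\label{sec:flat}

Take $\delta$ from Proposition \ref{prop:layer}. After decreasing $r_0$ and $\omega_0$, we may assume that its hypotheses hold. By \eqref{sign0} and continuity in time, it gives
\begin{equation}\label{sign1}
\pm\phi_\e(\cdot,t)>0\quad\text{where}\quad\pm d_\G(\cdot,0)>2\omega+t^{1/4},\qquad0\le t\le(\delta r_0)^4 .
\end{equation}

\emph{Step 1: the level set becomes a graph.} We claim that for each $\lambda>0$ there are $\Lambda\ge1/\lambda$ and $\omega_0>0$ such that, with $t_1=(\Lambda\omega)^4$, the set $\G^\e_t$ is the normal graph of a function $h$ over $\G_t$ and
\begin{equation}\label{start}
|h|_{t^{1/4},5}\le\lambda\qquad\text{for }t_1/2\le t\le t_1 .
\end{equation}
If not, there are counterexamples with $\Lambda_n\to\infty$ and $t_n=(\Lambda_n\omega_n)^4\to0$. Note that $\tau_n=t_n/\e_n^4\to\infty$. Rescale by $t_n^{1/4}$ about arbitrary points $x_n\in\G^{\e_n}_{t_n}$. By \eqref{sign1}, along a subsequence the rescaled flows $\G_t$, $0\le t\le t_n$, converge smoothly to a static hyperplane $\Sigma$. At time $\e_n^4$ the level set lies within $3\omega_n=o(t_n^{1/4})$ of $\G_0$. Thus Lemma \ref{lem:rigid} applies, with this $\Sigma$.

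By \eqref{sign1}, every point of $\G_t\cup\G^{\e_n}_t$ with $t\le t_n$ is within $Ct_n^{1/4}$ of $\G^{\e_n}_{t_n}$. As the points $x_n$ were arbitrary, the claim holds for large $n$. This is a contradiction.

\emph{Step 2: continuation.} Let $K\ge1$ bound the evolution operator of $\p_t+\mathcal A(t)$ in the supremum norm, for $0\le t\le T$. Choose $\eta_1\le\eta_*$ so small that $|h|_{t^{1/4},5}\le\eta_1$ makes the normal graph, in balls of a fixed radius, a graph of small slope over a hyperplane. Under this condition, \eqref{reach} and the formulas for $A$ and $V$ of a graph show the following for $0<r\le1$:
\begin{equation}\label{graphreg}
\sum_{k=2}^5r^{k-1}|\nabla^kh|+\sum_{k=0}^1r^{k+3}|\nabla^k\p_th|\le C
\quad\Longrightarrow\quad\text{(R2) holds with }\rho=cr/\e .
\end{equation}
In particular, $r=\min\{1,t^{1/4}\}$ gives (R2) with $\rho=c\tau^{1/4}$.

Let $\lambda<\eta_1$. Let $t_*\in[t_1,T]$ be the largest time such that, on $[t_1/2,t_*]$, the solution exists, (R1) holds, and $\G^\e_t$ is a normal graph with
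\begin{equation}\label{boot}
|h|_{t^{1/4},5}\le\eta_1,\qquad|h|\le2K\lambda t_1^{1/4}.
\end{equation}
The constants in the rest of this step do not depend on $\lambda$. We have $\e\le\omega\le\lambda t_1^{1/4}$, so $\tau\ge\lambda^{-4}$ for $t\ge t_1$. For small $\lambda$, Proposition \ref{prop:key} shows that (R1) is strict on $[t_1,t_*]$. On the same interval, Lemma \ref{lem:schauder} and Corollary \ref{cor:G} give
\begin{align}
|h|_{t^{1/4},4}&\le C\lambda(t_1/t)^{1/4}+C(\e t^{-1/4})^{5/4}\le C\lambda(t_1/t)^{1/4},\label{h4}\\
|h|_{t^{1/4},5}&\le C\lambda(t_1/t)^{1/4}+C(\e t^{-1/4})^{1/4}\le C\lambda^{1/4}.\label{h5}
\end{align}
By \eqref{graph}, \eqref{quad}, \eqref{h4} and Corollary \ref{cor:G},
\[
|\p_th+\mathcal A(t)h|\le C\lambda^2t_1^{1/2}t^{-5/4}+C\e^{5/4}t^{-17/16}.
\]
Both powers of $t$ are integrable at infinity. Duhamel's formula and \eqref{start} yield
\[
|h|\le\big(K\lambda+C\lambda^2+C\lambda^{5/4}\big)t_1^{1/4}\qquad\text{on }[t_1,t_*].
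\]
Fix $\lambda$ so small that this bound and \eqref{h5} make both inequalities in \eqref{boot} strict. Then $t_*=T$.

\emph{Step 3: conclusion.} Now $t_1=C\omega^4$, and \eqref{h4} gives (iii). Assertion (i) follows from \eqref{sign1} for $t\le t_1$. For $t\ge t_1$ it follows from \eqref{boot} by continuity, because $\phi_\e$ does not vanish off the graph. Finally, $u$ is $c\tau^{1/4}$-regular for all $1\le\tau\le T\e^{-4}$. So (ii) follows from Proposition \ref{prop:key} for large $\tau$, and from (R1) for bounded $\tau$. \qed

\section{Proof of Theorem \ref{thm:energy}}\label{sec:energy}

In this section $N\in\{2,3\}$. To a function $\phi$ we associate the measures
\[
\nu_\e=\Big(\frac\e2|\nabla\phi|^2+\frac{f(\phi)}\e\Big)dx,\qquad
\alpha_\e=\frac1\e\Big(\e\Delta\phi-\frac{f'(\phi)}\e\Big)^2dx .
\]
For $u=\phi(\e\,\cdot)$ we define the density ratio
\[
\Theta(x,r)=\frac1{\sigma|B_r^{N-1}|}\int_{B_r(x)}\Big(\frac12|\nabla u|^2+f(u)\Big).
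\]
We use the following known results.
\begin{itemize}
\item[(RS)] Let $\e_n\to0$ and $\phi_n\in H^2_{loc}(\R^N)$, and suppose that $\nu_{\e_n}\to\nu$ and $\alpha_{\e_n}\to\alpha$ as Radon measures. Then $\nu=\sigma\|\mathbf V\|$ for an integral $(N-1)$-varifold $\mathbf V$. It has a generalized mean curvature $\mathbf H$, and $|\mathbf H|^2\nu\le\alpha$. See \cite[Theorems 4.1 and 5.1]{RS}.
\item[(S)] If an integral varifold has $\mathbf H\in L^2$ and its weight dominates the area measure of a smooth hypersurface, then $\mathbf H$ equals the mean curvature vector of that hypersurface almost everywhere on it. See \cite{Sch}.
\item[(AW)] There is $\beta=\beta(N)>0$ such that the following hold. A nonzero stationary integral $(N-1)$-varifold in $\R^N$ with density at infinity at most $1+\beta$ is a hyperplane of multiplicity one \cite{Al}. An entire solution of $\Delta u=f'(u)$ with $\limsup_{r\to\infty}\Theta(0,r)\le1+\beta$ belongs to $\mathcal P$ \cite[Section 11]{KW}. (Entire solutions automatically satisfy $|u|\le1$, by the Keller--Osserman bound.)
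\end{itemize}

We first show that the Allen--Cahn energy is controlled by $\mathcal E_\e$.

\begin{lemma}\label{lem:area}
If $u\in1+H^2_0(D)$, then $\int(|\nabla^2u|^2+|\nabla u|^2+f(u))\le C\e^{-2}\int w(u)^2$. In particular, $\nu_\e(\R^N)\le C\mathcal E_\e(\phi)$.
\end{lemma}

\begin{proof}
Multiplying $w=w(u)$ by $f'(u)1_{\{|u|>1\}}$ and integrating gives $\int_{|u|>1}f'(u)^2\le\int w^2$. Where $|u|\le1$ we have $f'(u)^2\le4f(u)$. Hence
\[
\int|\nabla^2u|^2=\int(\Delta u)^2\le C\int(w^2+f(u)).
\]
We next use an interpolation inequality of the type in \cite{CDFL}. On a unit cube, choose an affine function $l$ with $\|u-l\|_{H^1}\le C\|\nabla^2u\|_{L^2}$. The set where $\big||l|-1\big|<c|\nabla l|$ lies in two slabs of width $2c$, so $|\nabla l|\le C\||l|-1\|_{L^2}$. Also $(|u|-1)^2\le4f(u)$. Summing over cubes, we get
\[
\int|\nabla u|^2\le C\int\big(|\nabla^2u|^2+f(u)\big)\le C\int\big(w^2+f(u)\big).
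\]
Finally, Pohozaev's identity gives
\[
\frac{N-2}2\int|\nabla u|^2+N\int f(u)=-\int w\,x\cdot\nabla u\le C\e^{-1}\|w\|_{L^2}\|\nabla u\|_{L^2}.
\]
The three estimates and Young's inequality prove the lemma.
\end{proof}

\begin{lemma}\label{lem:allard}
For each $\delta>0$ there is $\kappa\in(0,1)$ with the following property. Let $u-1\in H^2(\R^N)$ have compact support, and let $R\ge\kappa^{-2}$. Suppose that for all $x\in\R^N$
\begin{equation}\label{allardhyp}
R^{3-N}\int_{B_R(x)}w(u)^2\le\kappa,\qquad\Theta(x,r)\le1+\beta/2\quad\text{for }\kappa R\le r\le R .
\end{equation}
Then $u(\cdot/\e)$ is $(\delta,\e\kappa R)$-flat. Moreover, $\Theta(x,r)\ge\frac12$ whenever $u(x)=0$ and $\kappa^{-1}\le r\le\kappa R$.
\end{lemma}

\begin{proof}
Take any sequence $u_n,R_n$ satisfying the hypotheses with $\kappa_n\to0$. It suffices to prove the conclusions for large $n$.

\emph{Step 1: blow-up limits.} Let $1\le r_n\le\kappa_nR_n$, and suppose that $\Theta_n(x_n,r)\le1+\beta$ for $r_n\le r\le R_n$. We claim that, along a subsequence, one of the following holds:
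\begin{itemize}
\item[(A)] $r_n$ is bounded, and $u_n(x_n+\cdot)\to p\in\mathcal P$ locally uniformly and in $H^1_{loc}$;
\item[(B)] $r_n\to\infty$, and the measures $\nu_{1/r_n}$ of $u_n(x_n+r_n\cdot)$ converge either to $0$ or to $\sigma$ times the area measure of a hyperplane.
\end{itemize}
If $r_n$ is bounded, the translates of $u_n$ are bounded in $H^1_{loc}\subset L^6_{loc}$. Also $w(u_n)\to0$ in $L^2_{loc}$, by \eqref{allardhyp}. Hence they are bounded in $H^2_{loc}$, which embeds compactly in $C^0_{loc}\cap H^1_{loc}$. The limit solves $\Delta p=f'(p)$, and (AW) gives (A). If $r_n\to\infty$, the mass of $\alpha_{1/r_n}$ in any fixed ball is eventually at most $\kappa_n(r_n/R_n)^{3-N}\to0$. By (RS) the limit varifold is stationary, and (AW) gives (B).

In both cases $\limsup\Theta_n(x_n,r_n)\le1$ along the subsequence.

\emph{Step 2: upper density bound.} For large $n$ we have $\Theta_n(x,r)<1+\beta$ for all $x$ and all $1\le r\le R_n$. Otherwise, let $r_n\in[1,\kappa_nR_n]$ be the largest radius at which $\max_x\Theta_n(x,r)=1+\beta$, and let $x_n$ be a maximum point. This contradicts Step 1. So Step 1 applies to all choices of $x_n$ and $r_n\in[1,\kappa_nR_n]$. Taking $r_n=1$ gives (F1).

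\emph{Step 3: lower density bound.} Choose $r_*\ge1$ such that the function $\theta(x_N)$ has $\Theta(0,r)\ge\frac34$ for all $r\ge r_*$. Let $u_n(x_n)=0$. By (A), $\Theta_n(x_n,r_*)>\frac12$ for large $n$. Suppose that, starting from $r_*$, the function $\Theta_n(x_n,\cdot)$ first reaches $\frac12$ at some $r_n\le\kappa_nR_n$. By (A), $r_n\to\infty$. The limit measure in (B) then charges every ball about the origin, so it is carried by a hyperplane through the origin. This gives $\Theta_n(x_n,r_n)\to1$, a contradiction.

\emph{Step 4: flatness.} Let $u_n(x_n)=0$ and $1\le r_n\le\kappa_nR_n$. Along a subsequence, all limit points of $r_n^{-1}(\{u_n=0\}-x_n)$ lie in a hyperplane through the origin. In case (A) this follows from uniform convergence. In case (B), Step 3 places them in the support of the limit measure. This proves (F2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
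Take $\delta$ from Theorem \ref{thm:flat} and $\kappa$ from Lemma \ref{lem:allard}. Let $\nu_\e,\alpha_\e$ be the measures of $\phi_{\e,0}$. Their masses are bounded, by Lemma \ref{lem:area}. Let $(\nu,\alpha)$ be any subsequential limit, with $\nu=\sigma\|\mathbf V\|$ as in (RS). Write $\nu_0=\sigma\mathcal H^{N-1}\llcorner\G_0$.

The Modica--Mortola inequality \cite{MM} gives $\nu\ge\nu_0$. Removing one copy of $\G_0$ from $\mathbf V$ leaves an integral varifold $\mathbf V'$ supported in $\overline\Omega$. By (S), its mean curvature is again $\mathbf H$, and
\[
H^2\nu_0+\sigma|\mathbf H|^2\|\mathbf V'\|\le\alpha,\qquad\alpha(\R^N)\le\sigma\int_{\G_0}H^2+2\gamma .
\]
Thus $W':=\int|\mathbf H|^2d\|\mathbf V'\|\le2\gamma/\sigma$. Suppose that $\mathbf V'$ has mass $m>0$. The isoperimetric inequality \cite[7.1]{Al} and the first variation along the vector field $x$ give
\[
m^{\frac{N-2}{N-1}}\le C(mW')^{1/2},\qquad m\le C(mW')^{1/2}.
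\]
For $N=2,3$ these imply $W'\ge c(\Omega)>0$. Fix $\gamma\le\kappa/8$ with $2\gamma<\sigma c(\Omega)$. Then $\mathbf V'=0$. Hence $\nu_\e\to\nu_0$, and every limit $\alpha$ exceeds $H^2\nu_0$ by a measure of mass at most $\kappa/4$.

Choose $r_1\le1$ so small that $H^2\nu_0$ has mass at most $\kappa/4$ in every closed ball of radius $r_1$, and that the area ratios of $\G_0$ at radii up to $r_1$ are at most $1+\beta/4$. Mass on closed balls is upper semicontinuous under weak convergence. By compactness of the range of centers and radii, \eqref{allardhyp} therefore holds with $R=r_1/\e$ for all small $\e$. So $\phi_{\e,0}$ is $(\delta,\kappa r_1)$-flat.

By the lower density bound in Lemma \ref{lem:allard}, every limit point of $\G^\e_0$ lies in $\operatorname{spt}\nu_0=\G_0$. For fixed small $\omega$ and small $\e$, the datum thus has a constant sign on each of the finitely many components of $\{|d_\G(\cdot,0)|>\omega/2\}$. The $L^1$ convergence identifies these signs. So \eqref{sign0} holds with some $\omega=\omega_\e\ge\e$ tending to $0$.

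Theorem \ref{thm:flat} now gives all the assertions except the convergence of energies. For $t\ge t_0>0$, \eqref{key} holds with $\rho=c(t_0)/\e$. Together with \eqref{wexp}, it gives $\mathcal E_\e(\phi_\e)=\frac\sigma2\int_{\G^\e_t}H^2+o(1)$. The $C^4$ convergence of $\G^\e_t$ finishes the proof.
\end{proof}

\begin{rmk}
For $N=2$, the second condition in \eqref{recovery} may be replaced by $\sup_\e\mathcal E_\e(\phi_{\e,0})<\infty$ together with $\nu_\e(\R^2)\to\sigma\mathcal H^1(\G_0)$. Indeed, $\nu_\e\to\nu_0$ then follows directly. The first quantity in \eqref{allardhyp} is at most $2r_1\mathcal E_\e(\phi_{\e,0})$, which is small with $r_1$.
\end{rmk}

\section{Spectrum condition and proof of Theorem \ref{thm:stab}}\label{sec:stab}

\subsection{The spectrum condition along the solution}
Let
\[
Q_u(\psi)=\int_D(L_u\psi)^2+f'''(u)w(u)\psi^2
\]
be the quadratic form of $F'(u)$. In this section $\|\cdot\|$ denotes the $L^2$ norm, on $D$ or on $M_\tau$. The next result is a version of \cite[Theorem 1.2]{FL} at the true solution, with constants controlled by the regularity scale. The decomposition in its proof follows \cite{XC,FL}, and the two cancellations are those found in \cite{FL}.

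\begin{proposition}\label{prop:spec}
Under the hypotheses of Proposition \ref{prop:key}, with $\rho$ large, we have at time $\tau_1$
\[
Q_u(\psi)\ge-C\rho^{-4}\|\psi\|^2\qquad\text{for all }\psi\in H^2_0(D).
\]
\end{proposition}

\begin{proof}
Put $a=1/\rho$. Write $\psi=\psi^\top+\psi^\bot$, where
\begin{equation}\label{orth}
\psi^\top=Z(s)\zeta_\rho\theta',\qquad\int\psi^\bot\zeta_\rho\theta'\,dz=0\quad\text{for all }s .
\end{equation}
Then $\|Z\|\le C\|\psi\|$. The Ricci curvature of $M_{\tau_1}$ is $O(a^2)$, so Bochner's formula gives
\[
\|Z\|_*:=\|\nabla^2Z\|+a\|\nabla Z\|+a^2\|Z\|\le C\big(\|\Delta_MZ\|+a^2\|Z\|\big).
\]
We first estimate $Q_U$. The cut-off $\zeta_\rho$ produces only errors with coefficients smaller than any power of $a$, and we omit it from the formulas.

\emph{The kernel term.} By \eqref{lap},
\begin{equation}\label{Ltop}
L_U\psi^\top=-HZ\theta''-\theta'\Delta_MZ+bZ+\mathfrak r,\qquad\|\mathfrak r\|\le Ca\|Z\|_* .
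\end{equation}
Here $b=|A|^2z\theta''+f'''(\theta)U_2\theta'$ is even in $z$ and of size $a^2$. Since $\theta''$ is odd and $J=1+zH+O(a^2z^2)$, the inner product of the first term in \eqref{Ltop} with the others is $O(a^2\|Z\|\|Z\|_*)$. Hence
\[
\|L_U\psi^\top\|^2\ge\Big(\int_\R\theta''^2\Big)\int_MH^2Z^2+c\|Z\|_*^2-Ca^4\|Z\|^2 .
\]
By \eqref{wexp}, the terms of weights $1$ and $3$ in $f'''(U)w(U)\theta'^2J$ are odd in $z$, and the term of weight $2$ is $-3H^2z\theta\theta'^3$. By \eqref{ident} and the symmetry of $\LL$, we have $3\int z\theta\theta'^3=\int\theta''^2$. So the integrals of $H^2Z^2$ cancel, and
\begin{equation}\label{Q1}
Q_U(\psi^\top)\ge c\|Z\|_*^2-Ca^4\|Z\|^2 .
\end{equation}

\emph{The cross term.} Put $Y=a^2\|Z\|+a\|Z\|_*$. By \eqref{ident} and \eqref{wexp}, up to errors of norm $O(Y)$,
\[
L_U(-HZ\theta'')=HZf'''(\theta)\theta'^2,\qquad f'''(U)w(U)\psi^\top=-HZf'''(\theta)\theta'^2 .
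\]
These two contributions cancel after an integration by parts. Also $\|bZ+\mathfrak r\|\le CY$. It remains to bound $\iint\Delta_MZ\;\theta'\,(L_U\psi^\bot)J\,dz\,ds$. The operator $JL_U-(\LL-\Delta_M)$ has order two and coefficients $O(a(1+|z|))$. The operator $\LL-\Delta_M$ contributes only cut-off errors, by $\LL\theta'=0$ and \eqref{orth}. Therefore the associated bilinear form satisfies
\begin{equation}\label{Q2}
|Q_U(\psi^\top,\psi^\bot)|\le CY\|\psi^\bot\|_{H^2}.
\end{equation}

\emph{The orthogonal term.} Take smooth functions $\chi_1,\chi_2$ of $d/\sqrt\rho$ with $\chi_1^2+\chi_2^2=1$, where $\chi_1=1$ for $|d|\le\sqrt\rho$ and $\chi_1=0$ for $|d|\ge2\sqrt\rho$. With $q_i=\chi_i\psi^\bot$,
\[
\int\psi^\bot L_U\psi^\bot\ge\sum_{i=1,2}\int\big(|\nabla q_i|^2+f''(U)q_i^2\big)-Ca\|\psi^\bot\|^2 .
\]
On the support of $q_2$ we have $f''(U)\ge1$. On the support of $q_1$ we have $J=1+O(\sqrt a)$. On each normal line, the spectral gap gives
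\[
\int\big(|\p_zq_1|^2+f''(\theta)q_1^2\big)dz\ge c\int\big(|\p_zq_1|^2+q_1^2\big)dz-C\Big(\int q_1\theta'dz\Big)^2,
\]
and the last term is negligible by \eqref{orth}. Thus $\int\psi^\bot L_U\psi^\bot\ge c\|\psi^\bot\|^2$. Since $\psi^\bot\in H^2_0$, this implies $\|L_U\psi^\bot\|\ge c\|\psi^\bot\|_{H^2}$. As $w(U)=O(a)$,
\begin{equation}\label{Q3}
Q_U(\psi^\bot)\ge c\|\psi^\bot\|^2_{H^2}.
\end{equation}

Combining \eqref{Q1}--\eqref{Q3}, we get $Q_U(\psi)\ge c(\|Z\|_*^2+\|\psi^\bot\|^2_{H^2})-Ca^4\|Z\|^2$. Finally, by \eqref{key},
\[
|Q_u(\psi)-Q_U(\psi)|\le Ca^4\|\psi\|_{H^2}^2\le Ca^4\big(\|Z\|^2+\|Z\|_*^2+\|\psi^\bot\|_{H^2}^2\big).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:stab}}
Let $\mathcal B$ be the convex set of data with $\|\phi-\Phi_\e\|_\infty\le c_1$. Such a datum satisfies (F1) with constant $c_1+o(1)$, and its zeros lie within $Cc_1\e$ of $\G_0$. Choose $c_1$ small depending on $\delta$, and then $r_0$ and $\e$ small. Then Theorem \ref{thm:flat} applies with $\omega=\e$ to every datum in $\mathcal B$.

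For the corresponding solutions, \eqref{h5} gives $|h|_{t^{1/4},5}\le C\tau^{-1/16}$ when $\tau\ge C$. So \eqref{graphreg} applies with $r=\min\{1,t^{1/4}\tau^{1/64}\}$. That is, $u$ is regular at the larger scale $c\min\{\e^{-1},\tau^{17/64}\}$. For large $\tau$, Proposition \ref{prop:spec} then gives
\[
Q_u(\psi)\ge-C(\e^4+\tau^{-17/16})\|\psi\|^2 .
\]
For bounded $\tau$, (P2) gives $Q_u(\psi)\ge-C\tau^{-1/2}\|\psi\|^2$. The integral of these coefficients over $(0,T\e^{-4})$ is bounded independently of $\e$. Hence every solution of $\p_\tau\psi+F'(u)\psi=0$ with clamped boundary conditions satisfies $\|\psi(\tau)\|\le C\|\psi(0)\|$. Differentiating the flow along the segment joining two data in $\mathcal B$ proves \eqref{lip} for them. This settles case (a) if $2c_0\le c_1$.

In case (b), $u$ exists globally, by energy dissipation and Lemma \ref{lem:area}. The difference $v=u-\bar u$ satisfies $\|v(0)\|\le c_0$. We use the favorable signs of the highest nonlinear terms, observed in \cite{FL}. With $g=f'f''$ we have
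\[
F(u)=\Delta^2u+2\Delta u-\Delta(u^3)-3u^2\Delta u+g(u),
\]
and integration by parts gives
\begin{multline*}
\int v\big(F(u)-F(\bar u)\big)=\int(\Delta v)^2+12v^2|\nabla v|^2+9v^2\nabla v\cdot\nabla\bar u-6\bar uv^2\Delta\bar u\\
-\big(9\bar uv^2+(6\bar u^2-2)v\big)\Delta v+v\big(g(\bar u+v)-g(\bar u)\big).
\end{multline*}
The last term is at least $2v^6-Cv^2$. By Young's inequality and (P2) for $\bar u$,
\[
\frac d{d\tau}\|v\|^2+\|\Delta v\|^2\le C\tau^{-1/2}\|v\|^2,\qquad0<\tau\le1 .
\]
So $\|v(\tau)\|\le C\|v(0)\|$ on $[0,1]$. Since $N\le3$, there is also a time $\tau'\in(0,1)$ with $\|v(\tau')\|_\infty\le C\|v(\tau')\|_{H^2}\le Cc_0$. By Lemma \ref{lem:short}, $\|\bar u(\tau')-\bar u(0)\|_\infty\le c_1/2$ if $c_0$ and $\e$ are small. Both solutions then belong to $\mathcal B$ at time $\tau'$, and we restart the flow there. The shift in time moves $\G_t$ by only $O(\e^4)$. \qed

\subsection{Proof of Proposition \ref{prop:sharp}}
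Let $\bar\phi_{\e,0}$ be a smooth radial modification of $\Phi_\e$, with exponentially small error, which equals $\pm1$ outside a small fixed neighborhood of $\G_0$. For large $R$, choose a radial $b\in C_c^\infty(\R^2)$ with $|b(x)-1-\theta(R-|x|)|\le1/R$. Put $\phi_{\e,0}=\bar\phi_{\e,0}+b(\cdot/\e)$, so that $\|\phi_{\e,0}-\Phi_\e\|_{L^2}\le C_R\,\e$. The solution is radial and, for $\e$ small depending on $R$, its datum satisfies (F1) with constant $C/R$. Let
\[
\bar r_1=(R^4+2\tau)^{1/4},\qquad\bar r_2=(\e^{-4}+2\tau)^{1/4}.
\]
Both solve $r'=1/(2r^3)$, which is \eqref{willmore} for circles.

Fix a large $\tau_0$, then take $R$ large and $\e$ small. By Lemma \ref{lem:short}, for $1\le\tau\le\tau_0$ the set $M_\tau$ consists of two circles of radii $r_1,r_2$, and
\begin{equation}\label{circ}
\text{(R1) holds},\qquad|r_i-\bar r_i|\le1,\qquad|r_i'|\le\tau^{-3/4}.
\end{equation}
In fact $|r_i-\bar r_i|\le\frac12$ there. As long as \eqref{circ} holds and $\tau\le T\e^{-4}$, we have $r_i\ge\tau^{1/4}$ and $r_2-r_1\ge1/(10\e)$. So $u$ is $c\tau^{1/4}$-regular, with an absolute constant $c$. For $\tau\ge\tau_0$, Proposition \ref{prop:key} makes (R1) strict and gives
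\[
r_i'=\frac1{2r_i^3}+O(\tau^{-7/6}).
\]
As $r\mapsto r^{-3}$ is decreasing, we get $|r_i-\bar r_i|\le\frac12+C\tau_0^{-1/6}<1$. Also $|r_i'|<\tau^{-3/4}$. Thus \eqref{circ} persists up to $T\e^{-4}$. Hence $\e r_1\to(2t)^{1/4}$, and by Proposition \ref{prop:key} the solution tends to $1$ inside this circle. \qed

\appendix
\section{Inner expansions}\label{app}

A complete contraction of $\nabla^{k_1}A\otimes\dots\otimes\nabla^{k_m}A$ has \emph{degree} $m$ and \emph{weight} $\sum(k_i+1)$. We use the same words for the product $\prod|\nabla^{k_i}A|$. A \emph{term of weight $j$} is a finite sum of contractions of weight $j$, each multiplied by a Schwartz function of $z$. Up to weight $3$, the following computation is the classical one; see \cite{LM,XW} and \cite[Appendix A]{FL}. The hypersurface is not assumed to satisfy any evolution equation.

\begin{lemma}\label{lem:inner}
There are terms $U_2,U_3,U_4$, of weights $2,3,4$ and degree at least $2$, which vanish at $z=0$ and are respectively odd, even and odd in $z$, such that $U^I=\theta+U_2+U_3+U_4$ satisfies
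\begin{gather}
w(U^I)=-H\theta'+\tfrac12H^2z\theta'+w_3+\mathcal R',\label{wexp}\\
F(U^I)=\W\theta'+\mathcal R .\notag
\end{gather}
Here $w_3$ is an even term of weight $3$. Where $|zA|\le\frac12$, the remainders are bounded by a rapidly decreasing function of $z$ times a finite sum of products $\prod|\nabla^{k_i}A|$ of degree at least $2$. These products have weight at least $4$ for $\mathcal R'$, and at least $5$ for $\mathcal R$.
\end{lemma}

\begin{proof}
If $g$ is a Schwartz function with $\int g\theta'=0$, then
\[
\theta'(z)\int_0^z\theta'(z_1)^{-2}\int_{z_1}^\infty g\theta'\,dz_2\,dz_1
\]
is a Schwartz solution of $\LL q=g$. Adding multiples of $\theta'$ and repeating, we can solve $\LL^2q=g$ with $q(0)=0$. If $g$ is even or odd, then $q$ has the same parity.

The coefficients in \eqref{lap} are smooth functions of $zA$, multiplied in the first-order part of $\Delta_z$ by $z\nabla A$. Taylor's formula gives
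\begin{align*}
\tr\big(A(I+zA)^{-1}\big)&=H-z|A|^2+z^2\tr A^3-z^3\tr A^4+\cdots,\\
\Delta_z&=\Delta_M+z\Delta^{(1)}+\cdots,\qquad\Delta^{(1)}=-2A:\nabla^2-\nabla H\cdot\nabla .
\end{align*}
We sort $w(U^I)$ and $F(U^I)$ by weight, with primes denoting $\p_z$:
\begin{align*}
w_1&=-H\theta',\qquad w_2=\LL U_2+|A|^2z\theta',\qquad w_3=\LL U_3-HU_2'-z^2\theta'\tr A^3,\\
w_4&=\LL U_4-HU_3'+z|A|^2U_2'+z^3\theta'\tr A^4-\Delta_MU_2+3\theta U_2^2,\\
F_1&=\LL w_1=0,\qquad F_2=\LL w_2+H^2\theta'',\\
F_3&=\LL w_3-Hw_2'+z|A|^2w_1'-\Delta_Mw_1+6\theta U_2w_1,\\
F_4&=\LL w_4-Hw_3'+z|A|^2w_2'-z^2w_1'\tr A^3-\Delta_Mw_2-z\Delta^{(1)}w_1\\
&\qquad+6\theta(U_2w_2+U_3w_1).
\end{align*}

\emph{Weight $2$.} Let $U_2$ be the odd solution of $\LL U_2=(\frac12H^2-|A|^2)z\theta'$. Then $w_2=\frac12H^2z\theta'$, and $F_2=0$ by \eqref{ident}.

\emph{Weight $3$.} We have $F_3=\LL^2U_3+\theta'\Delta_MH+g_3$, where $g_3$ is even in $z$ and cubic in $A$. Let $U_3$ be the even solution of $\LL^2U_3=-(1-\Pi)g_3$ which vanishes at $z=0$. Then $F_3=\Pi F_3$. We have $\int(z\theta')'\theta'=\frac\sigma2$ and $\int z\theta''\theta'=-\frac\sigma2$. By \eqref{ident},
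\[
\int6\theta\theta'^2U_2=-\int\theta''\LL U_2=\frac\sigma2\Big(\frac12H^2-|A|^2\Big).
\]
Therefore
\[
\frac1\sigma\int F_3\theta'=-\frac14H^3+\frac12H|A|^2+\Delta_MH-\frac H2\Big(\frac12H^2-|A|^2\Big)=\W .
\]

\emph{Weight $4$.} The functions $w_1,w_3,U_3$ are even, and $w_2,U_2$ are odd. So $F_4=\LL^2U_4+g_4$, where $g_4$ is odd and has degree at least $2$. In particular $\int g_4\theta'=0$. The odd solution of $\LL^2U_4=-g_4$ gives $F_4=0$.

The only contributions of degree one are $-H\theta'$ in $w(U^I)$ and $\theta'\Delta_MH$ in $F(U^I)$. Every contribution contains a Schwartz factor in $z$. The bounds for $\mathcal R'$ and $\mathcal R$ now follow from the Taylor remainders in $zA$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} N.~D. Alikakos, P.~W. Bates, and X.~Chen. Convergence of the Cahn--Hilliard equation to the Hele-Shaw model. \emph{Arch. Ration. Mech. Anal.}, 128:165--205, 1994.

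\bibitem{Al} W.~K. Allard. On the first variation of a varifold. \emph{Ann. of Math.}, 95:417--491, 1972.

\bibitem{BP} G.~Bellettini and M.~Paolini. Approssimazione variazionale di funzionali con curvatura. \emph{Seminario di Analisi Matematica, Univ. Bologna}, 87--97, 1993.

\bibitem{XC} X.~Chen. Spectrum for the Allen--Cahn, Cahn--Hilliard, and phase-field equations for generic interfaces. \emph{Comm. Partial Differential Equations}, 19:1371--1395, 1994.

\bibitem{YC} Y.~Chen. Volume preserving Willmore flow in a generalized Cahn--Hilliard flow. arXiv:2412.01633.

\bibitem{CDFL} M.~Chermisi, G.~Dal Maso, I.~Fonseca, and G.~Leoni. Singular perturbation models in phase transitions for second-order materials. \emph{Indiana Univ. Math. J.}, 60:367--409, 2011.

\bibitem{dMS} P.~de Mottoni and M.~Schatzman. Geometrical evolution of developed interfaces. \emph{Trans. Amer. Math. Soc.}, 347:1533--1589, 1995.

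\bibitem{Fe} H.~Federer. Curvature measures. \emph{Trans. Amer. Math. Soc.}, 93:418--491, 1959.

\bibitem{FL} M.~Fei and Y.~Liu. Phase-field approximation of the Willmore flow. \emph{Arch. Ration. Mech. Anal.}, 241:1655--1706, 2021. arXiv:1904.11139.

\bibitem{FI} M.~Freguglia and M.~Inversi. Diffuse approximation of the Willmore energy via the Allen--Cahn first variation. arXiv:2612.31321.

\bibitem{He} O.~Hershkovits. Mean curvature flow of Reifenberg sets. \emph{Geom. Topol.}, 21:441--484, 2017.

\bibitem{KL} H.~Koch and T.~Lamm. Geometric flows with rough initial data. \emph{Asian J. Math.}, 16:209--235, 2012.

\bibitem{LY} C.~Liu and J.~Yang. Solutions with single radial interface of the generalized Cahn--Hilliard flow. arXiv:2209.14522.

\bibitem{LM} P.~Loreti and R.~March. Propagation of fronts in a nonlinear fourth order equation. \emph{European J. Appl. Math.}, 11:203--213, 2000.

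\bibitem{Lu} A.~Lunardi. \emph{Analytic Semigroups and Optimal Regularity in Parabolic Problems}. Birkh\"auser, Basel, 1995.

\bibitem{MM} L.~Modica and S.~Mortola. Un esempio di $\Gamma^-$-convergenza. \emph{Boll. Un. Mat. Ital. B}, 14:285--299, 1977.

\bibitem{RS} M.~R\"oger and R.~Sch\"atzle. On a modified conjecture of De Giorgi. \emph{Math. Z.}, 254:675--714, 2006.

\bibitem{SS} E.~Sandier and S.~Serfaty. Gamma-convergence of gradient flows with applications to Ginzburg--Landau. \emph{Comm. Pure Appl. Math.}, 57:1627--1672, 2004.

\bibitem{Sch} R.~Sch\"atzle. Lower semicontinuity of the Willmore functional for currents. \emph{J. Differential Geom.}, 81:437--456, 2009.

\bibitem{So} V.~A. Solonnikov. On boundary value problems for linear parabolic systems of differential equations of general form. \emph{Trudy Mat. Inst. Steklov.}, 83:3--163, 1965.

\bibitem{KW} K.~Wang. A new proof of Savin's theorem on Allen--Cahn equations. \emph{J. Eur. Math. Soc.}, 19:2997--3051, 2017. arXiv:1401.6480.

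\bibitem{WW} K.~Wang and J.~Wei. Second order estimate on transition layers. \emph{Adv. Math.}, 358:106856, 2019.

\bibitem{XW} X.~Wang. Asymptotic analysis of phase field formulations of bending elasticity models. \emph{SIAM J. Math. Anal.}, 39:1367--1401, 2008.

\bibitem{Wh} B.~White. A local regularity theorem for mean curvature flow. \emph{Ann. of Math.}, 161:1487--1519, 2005.

\end{thebibliography}
\end{document}
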